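# Complete Dictionary Recovery from Sparsity Alone: Arbitrary Coefficient Values at Linear Sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of an invertible matrix $A_0$ from $Y=A_0X_0\in\mathbb R^{n\times p}$, where $X_0$ is sparse. Known polynomial-time guarantees at linear sparsity use randomness in the *values* of the nonzero coefficients, through independence, symmetric signs or vanishing mixed moments. We show that no such assumption is needed. Take any matrix $V$ with polynomial bit length and enough nonzeros in each row, and form $X_0$ by keeping each entry independently with a small constant probability. We give a polynomial-time algorithm that recovers $A_0$ and $X_0$ exactly. If the coefficients have bounded kurtosis, $O(n^2\log^2 n)$ samples suffice, however the values within a column depend on one another.

In this model the true solution need not optimize the usual $\ell^1$ and $\ell^4$ objectives. We replace them by a convex feasibility problem that splits the data into layers by magnitude. Our main geometric result is that any two feasible points are correlated, with a constant that does not depend on the number of layers.

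## I. Introduction

Suppose that $p$ signals in $\mathbb R^n$ are all sparse in one unknown basis. Is their sparsity enough to find that basis efficiently? This is the complete case of *dictionary learning* (DL).

Sun, Qu and Wright [1], [2] gave the first polynomial-time algorithm that allows a constant fraction of nonzero coefficients. Their coefficients are i.i.d. Bernoulli–Gaussian, so their problem is also an instance of independent component analysis (ICA). They asked whether sparsity or independence is the property that makes recovery possible, and gave numerical evidence in favor of sparsity. Earlier, Spielman, Wang and Wright [3] had asked for deterministic assumptions on the coefficients that permit recovery.

We prove that the values of the coefficients can be entirely deterministic. Randomness is needed only in a mask that sets entries to zero.

### A. Theoretical and Algorithmic Challenges

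Write a coefficient vector as $x=\omega\odot v$, where $\omega$ is a Bernoulli($\theta$) mask and $v$ holds the values. Existing analyses use random signs in $v$ to cancel terms such as $\mathbb E[x_ix_jx_kx_l]$. Arbitrary values cause three difficulties.

1. There are about $n^4$ such terms, and together they can overwhelm the $n$ terms that identify the basis.
2. The energy of $v$ may be spread over many orders of magnitude, so no single threshold or moment sees most of it.
3. The coefficients are correlated. Whitening no longer makes the dictionary orthogonal, and projecting out one recovered row disturbs the others.

### B. An Instructive Example

Let $n$ be a power of $4$, and let $v$ be uniform over $\sqrt n$ rows $h_1,\dots,h_{\sqrt n}$ of a Hadamard matrix. Every nonzero coefficient is $\pm1$. Consider the dense combination $s=h_1^*x/\sqrt n$. Given $v$, its variance is $\theta(1-\theta)$. Its conditional mean is $\theta\sqrt n$ if $v=h_1$ and zero otherwise. For $\theta\sqrt n\ge1$ it follows that

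$$
\frac{\mathbb E|s|}{(\mathbb Es^2)^{1/2}}\le\frac{2}{\sqrt\theta\,n^{1/4}},\qquad \frac{\mathbb Es^4}{(\mathbb Es^2)^2}\ge\frac{\sqrt n}{4}.
$$

For a true coefficient $x_i$, these ratios are $\sqrt\theta$ and $1/\theta$. So for fixed $\theta$ and large $n$, the dense combination looks sparser than every true coefficient. After whitening, the true directions neither minimize the $\ell^1$ objective nor maximize the $\ell^4$ objective over the sphere, even with infinitely many samples.

### C. Dictionary Recovery and Our Results

We observe

$$
Y=A_0X_0,\qquad X_0=\Omega\odot V,\qquad \Omega\sim_{i.i.d.}\mathrm{Ber}(\theta),
$$

where $A_0\in\mathbb R^{n\times n}$ is invertible, $n\ge2$, and $V$ does not depend on $\Omega$. Recovery means finding $A_0$ and $X_0$ up to permutation and scaling of the atoms.

**Theorem 1.1 (Arbitrary values).** *There are an absolute constant $\theta_\star>0$, a polynomial $p_\star$ and a randomized polynomial-time algorithm with the following property. Let $0<\theta\le\theta_\star$, let $b\ge1$ be an integer, and let $\alpha\in(0,1]$ and $\eta\in(0,1)$. Suppose that:*

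- *the singular values of $A_0$ lie in $[2^{-b},2^b]$;*
- *$V\in\mathbb R^{n\times p}$ is any fixed matrix whose nonzero entries have magnitudes in $[2^{-b},2^b]$;*
- *every row of $V$ has at least $\alpha p$ nonzero entries.*

*If $p\ge p_\star(n,b,1/(\alpha\theta),1/\eta)$, then the algorithm, given $Y,b,\alpha\theta,\eta$, recovers $A_0$ and $X_0$ exactly with probability at least $1-\eta$.*

The values may be nonnegative, of low rank or adversarially correlated. Their dynamic range and the condition number of $A_0$ may both be exponentially large. Since $V$ may contain zeros, the supports may also be strongly correlated.

The requirement that $V$ not depend on $\Omega$ cannot simply be dropped. An adversary who sees $\Omega$ can make every column of $X_0$ sum to zero. Then $A_0$ and $A_0+a\mathbf 1^*$ generate the same data for every vector $a$.

A fourth-moment bound on individual coefficients gives an explicit sample size.

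**Theorem 1.2 (Bounded kurtosis).** *Let $\theta\le\theta_\star$ and let $A_0$ be any invertible matrix. Let the columns of $V$ be i.i.d. copies of any random vector $v$ such that $x=\omega\odot v$ satisfies $0<\mathbb Ex_i^4\le K(\mathbb Ex_i^2)^2<\infty$ for all $i$. If*

$$
p\ge C\,\eta^{-1}K^2n^2\log^2(nK/\eta),
$$

*then $A_0$ and $X_0$ can be recovered exactly, with probability at least $1-\eta$, in time polynomial in $p$ and $b$. The algorithm is given $K$, $\eta$ and an integer $b\ge1$ such that every nonzero entry in row $i$ of $X_0$ has magnitude at least $2^{-b}(\mathbb Ex_i^2)^{1/2}$.*

The Bernoulli–Gaussian model is the special case with $K=3/\theta$. Our constants are far from practical: $\theta_\star$ is very small, and the exponent in the running time is a very large absolute constant.

### D. Main Ingredients and Innovations

As in [1], [3], we search for the rows of $X_0$ inside the known subspace $\mathrm{row}(Y)$.

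**1) A convex formulation in layers.** Split the coefficients into layers of dyadic magnitude. If a randomly masked layer is expressed in an unrelated orthobasis, its energy moves to smaller magnitudes, apart from a conditional mean of small total energy. We ask for a relaxed orthobasis, together with a layering of the data, that has this property. The requirement is convex.

**2) A two-sided overlap argument.** Suppose two solutions were unrelated. Energy would then move downward from the first to the second, and also from the second to the first. This is impossible, because both describe the same data. The interaction of two layers decays geometrically with their distance, so the number of layers does not enter the bound. This is why $\theta$ can be a constant.

**3) From weak correlation to exact rows.** The samples that use a given atom carry much energy in only one direction of $\mathrm{row}(Y)$. We use this fact to amplify a weak correlation, to reach a row exactly, to verify the row, and to deflate.

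**4) Preconditioning without moments.** We compute a linear map under which deleting one coefficient increases the norm of a sample by at most a factor of four. Rescaling and rejecting samples according to this norm bounds the kurtosis and preserves the needed properties of the mask.

### E. Prior Arts and Connections

*Theoretical dictionary learning.* The algorithm of [3] recovers complete dictionaries from i.i.d. symmetric values when $\theta=O(1/\sqrt n)$. The papers [1], [2] reach constant $\theta$ for Gaussian values. Later work studies subgradient descent [11], $\ell^4$ maximization [12], its population landscape [13], and local convergence of alternating minimization [14]. The recovery guarantees in that line also assume independent values.

For overcomplete dictionaries, the clustering methods of [8], [9] work up to sparsity about $\sqrt n$, with magnitudes bounded away from zero. Novikov and White [10] reach almost linear sparsity in a random model.

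*Dependent coefficients.* The closest results are those of Barak, Kelner and Steurer [4], Ma, Shi and Steurer [5], and Schramm and Steurer [6]. They allow dependent coordinates at linear sparsity, but require low-degree monomials that are not squares to have mean zero. The example of Section I-B violates this condition.

Awasthi and Vijayaraghavan [7] study a complementary semirandom model. There the supports are mostly adversarial, the values are independent and symmetric, and the sparsity is $\widetilde O(\sqrt n)$. The papers [4], [5], [7] cover overcomplete dictionaries, which we do not. Improper learning [15] avoids generative assumptions, but does not recover the dictionary.

A random support with arbitrary values is the standard model for the sparse component in robust PCA [16]. To our knowledge, no polynomial-time DL guarantee at linear sparsity was known in this model, even for values $\pm1$.

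*Independent component analysis.* With independent sources, about $n^2$ samples suffice for efficient recovery, and there is evidence that efficient algorithms need this many [18]. Theorem 1.2 has the same dependence on $n$, up to logarithms.

*Borrowed techniques.*

- Searching for a nearby dataset that satisfies the same moment certificate as the truth comes from robust estimation [19].
- Rounding by a Gaussian contraction is from [5], [6].
- Selecting a relaxed solution of minimum norm is used in list-decodable regression [20].
- Our trimmed regression adapts the spectrally constrained alternating minimization of Chen, Koehler, Moitra and Yau [21].
- Our preconditioner is an M-estimator of scatter [22], and damping by rejection appears in heavy-tailed ICA [17].
- Proposition 2.4 is a tensor form of the Burkholder–Rosenthal inequality [23].

### F. Notations

We write $(\cdot)^*$ for transposition, $x^i$ for the $i$-th row of $X$ and $x_t$ for its $t$-th column. For a random vector $x$, the symbol $x_i$ denotes a coordinate and $x_{-i}$ the remaining coordinates.

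Inner products and norms of vectors in $\mathbb R^p$, and of matrices with $p$ columns, are **averaged over the samples**:

$$
\langle h,h'\rangle=\frac1p\sum_th_th'_t,\qquad \|Z\|^2=\frac1p\sum_t\|z_t\|^2 .
$$

For other matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm. The vector $h1_S$ agrees with $h$ on $S$ and vanishes elsewhere.

The letter $C$ denotes absolute constants. We fix a sufficiently small absolute constant $\theta_0$ and set

$$
\beta=6\theta_0,\qquad \theta_\star=\theta_0/300,\qquad c_0=10^{-13},\qquad c_1=c_0/20 .
$$

Running time counts real arithmetic operations, with eigendecompositions and Gaussian sampling treated as exact. Section IV-C discusses the accuracy needed in the convex programs.

## II. The Geometry of the Layered Feasibility Problem

Let $\mathcal M_d$ be the set of fully symmetric tensors $M\in(\mathbb R^d)^{\otimes4}$ that are positive semidefinite as $d^2\times d^2$ matrices and satisfy $\sum_kM_{ijkk}=\delta_{ij}$. This convex set contains $\sum_ia_i^{\otimes4}$ for every orthobasis $(a_i)$.

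We write $M(\cdot,\cdot,\cdot,\cdot)$ for the multilinear form, $M(u)=M(u,u,u,u)$, and $(M\cdot S)_{ij}=\sum_{kl}M_{ijkl}S_{kl}$.

Fix an integer $L\ge0$. For sequences $W=(W^0,\dots,W^L)$ and $\Xi=(\Xi^0,\dots,\Xi^L)$ of $d\times p$ matrices, put

$$
N_M(W)=\sum_{\ell=0}^L4^{-\ell}\,\frac1p\sum_tM(w^\ell_t),\qquad \langle\Xi,W\rangle=\sum_{\ell=0}^L\langle\Xi^\ell,W^\ell\rangle .
$$

Given $Z\in\mathbb R^{d\times p}$ with orthonormal rows, the problem $\mathsf P(Z)$ asks for $M\in\mathcal M_d$ and $\Xi$ such that

$$
\Big\|Z-\sum_\ell\Xi^\ell\Big\|\le\sqrt d/4,\tag{P1}
$$

$$
\langle\Xi,W\rangle\le N_M(W)+10d\quad\text{for all }W,\tag{P2}
$$

$$
N_{M'}(\Xi)\le1200\big(\langle M,M'\rangle+\theta_0d\big)\quad\text{for all }M'\in\mathcal M_d.\tag{P3}
$$

Informally, (P2) says that layer $\ell$ consists of entries of size at least about $2^\ell$ in the basis $M$. Constraint (P3) says that these entries become much smaller in any basis unrelated to $M$. All three constraints are jointly convex in $(M,\Xi)$.

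### A. Main Geometric and Recovery Theorems

**Theorem 2.1 (Feasible points overlap).** *For all $d,p,L$ and $Z$, any two solutions $(M,\Xi)$ and $(M',\Xi')$ of $\mathsf P(Z)$ satisfy $\langle M,M'\rangle\ge c_0d$.*

Call a random vector $x\in\mathbb R^n$ **$(K,\sigma)$-regular** if the following hold for every $i$.

- **(R1)** $\mathbb P[x_i\ne0\mid x_{-i}]\le\theta_0$ almost surely.
- **(R2)** $\mathbb E[x_i^2\,\mathbb 1_{w^*x\ne0}]\ge\mathbb E[x_i^2]/257$ for every $w$ with $w_i\neq0$.
- **(R3)** $\mathbb Ex_i^2=1$, $\mathbb Ex_i^4\le K$ and $\mathbb E[xx^*]\succeq\sigma I$.

**Theorem 2.2 (Recovery for regular coefficients).** *Let the columns of $X$ be i.i.d. and $(K,\sigma)$-regular, let $Y=AX$ with $A$ invertible, and suppose*

$$
p\ge C\,\eta^{-1}\sigma^{-2}K^2n^2\log^2(nK/\eta).\tag{2.1}
$$

*Given $Y,K,\eta$ and an integer $b\ge1$ such that all nonzero entries of $X$ have magnitude at least $2^{-b}$, the algorithm below finds all rows of $X$ up to scale and order. It succeeds with probability at least $1-\eta$ and runs in time polynomial in $p$ and $b$.*

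Let $\mathcal R=\mathrm{row}(Y)$ and $L=\lceil\log_4(K/\theta_0)\rceil$. For $z\in[0,1]^p$, define a self-adjoint operator $T_z$ on $\mathcal R$ by

$$
\langle h,T_zh'\rangle=\frac1p\sum_tz_th_th'_t .
$$

For a unit vector $s\in\mathcal R$, let $\Pi_s$ be the orthogonal projector onto its span.

**Algorithm.** Start with an empty list $F$, and perform $n$ rounds of the following steps.

1. **Deflate.** Let the rows of $Z$ be an orthobasis of the orthogonal complement of $F$ in $\mathcal R$. Find a solution $(M,\Xi)$ of $\mathsf P(Z)$.

2. **Round.** Draw $\lceil(4n)^C\log(2n/\eta)\rceil$ matrices $G$ with i.i.d. standard Gaussian entries. For each vector $u$ in an orthonormal eigenbasis of each $M\cdot G$, form the *hint* $\hat s=u^*Z$.

3. **Amplify.** For each hint, minimize $\|Q\|_F$ over $z\in[0,1]^p$ and self-adjoint operators $Q$ on $\mathcal R$, subject to
$$
Q\succeq0,\qquad \operatorname{tr}Q\le1,\qquad \|T_z-Q\|\le3\beta,\qquad \langle\hat s,Q\hat s\rangle\ge c_1^2.\tag{2.2}
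$$
Let $E$ be the span of the eigenvectors of $Q$ with eigenvalue at least $c_1^4/2$. Its dimension is at most $2/c_1^4$. Take a $1/20$-net of its unit sphere.

4. **Make exact.** For each net point $s^{(0)}$, let $\mathcal H$ be its orthogonal complement in $\mathcal R$, and put
$$
\mathcal Z=\{z\in[0,1]^p:\ \langle h,T_zh\rangle\le\|h\|^2/16\text{ for all }h\in\mathcal H\}.
$$
Perform $b+3+\lceil\log_2p\rceil$ iterations of
$$
z\leftarrow\arg\min_{z\in\mathcal Z}\sum_t(1-z_t)\big(s^{(k)}_t\big)^2,\qquad s^{(k+1)}=\arg\min_{s\in s^{(0)}+\mathcal H}\sum_t(1-z_t)s_t^2 .
$$
Let $\hat S$ be the set on which the last iterate exceeds $2^{-b-2}$ in magnitude. If the vectors of $\mathcal R$ supported in $\hat S$ form a line, record a unit vector on that line as a candidate.

5. **Verify.** Add to $F$ one candidate $s$ that is not a multiple of a member of $F$ and satisfies
$$
T_{1_{\operatorname{supp}s}}\preceq\Pi_s+2\beta I.\tag{2.3}
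$$

A hint is discarded if (2.2) yields no solution.

### B. Useful Technical Lemmas and Proof Ideas for Regular Coefficients

The elements of $\mathcal M_d$ share several properties with orthobases.

**Lemma 2.3.** *Let $M\in\mathcal M_d$.*

*(a) For all $u,h$, we have $M(u,u,h,h)\ge0$ and $M(u,h,h,h)^2\le M(u,u,h,h)M(h)$. The function $u\mapsto M(u)$ is convex, and $M(u)\ge\|u\|^4/d$.*

*(b) As a $d^2\times d^2$ matrix, $M$ has trace $d$ and satisfies $M\preceq I$.*

*(c) $\sum_{k,l}(M\cdot e_ke_l^*)^2\preceq I$.*

The next inequality takes the place of cancellation by random signs. It uses only (R1).

**Proposition 2.4.** *Let $x$ satisfy (R1). Let $u_i=\phi(x_i)$, where $\phi$ is bounded and $\phi(0)=0$, and put $\xi_i=u_i-\mathbb E[u_i\mid x_1,\dots,x_{i-1}]$. For every $U\subseteq[n]$ and every $M\in\mathcal M_{|U|}$ indexed by $U$,*

$$
\mathbb E\,M(\xi_U)\le\sum_{i\in U}\mathbb E[u_i^4]\,\big(96M(e_i)+64\theta_0\big).
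$$

All the randomness of the data enters through one event. Write $S_i=\operatorname{supp}x^i$ and $\bar x^i=x^i/\|x^i\|$.

**Proposition 2.5.** *Under the assumptions of Theorem 2.2, the following hold for all $i$ with probability at least $1-\eta/2$.*

- **(G1)** *The rows of $X$ are linearly independent, and $|\|x^i\|^2-1|\le\theta_0$.*
- **(G2)** *$\|h1_{S_i}\|^2\le\beta\|h\|^2$ for all $h\in\operatorname{span}\{x^j:j\ne i\}$.*
- **(G3)** *$\|x^i1_{\operatorname{supp}(w^*X)}\|^2\ge1/300$ whenever $w_i\ne0$.*
- **(G4)** *There are $\Xi^0,\dots,\Xi^L\in\mathbb R^{n\times p}$ such that each row of $X-\sum_\ell\Xi^\ell$ has squared norm at most $9\theta_0$, and*
$$
\sum_\ell2^{2\ell/3}\frac1p\sum_t|\Xi^\ell_{it}|^{4/3}\le5,\qquad N_M(\Xi_U)\le600\sum_{j\in U}\big(M(e_j)+\theta_0\big)
$$
*for all $U\subseteq[n]$ and $M\in\mathcal M_{|U|}$. Here $\Xi_U$ keeps the rows in $U$.*

In the rest of this subsection, $X$ is a fixed matrix satisfying (G1)–(G4), with nonzero entries of magnitude at least $2^{-b}$. The list $F$ consists of multiples of true rows. The set $U$ indexes the remaining rows, and $d=|U|\ge1$.

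**Proposition 2.6 (The truth is feasible).** *There is an orthogonal matrix $O=[a_i]_{i\in U}$ with $\|Z-OX_U\|^2\le9\beta d$. The pair $M_\star=\sum_{i\in U}a_i^{\otimes4}$, $\Xi_\star=O\Xi_U$ solves $\mathsf P(Z)$, even with the constants $1/4$, $10$ and $1200$ halved.*

**Proposition 2.7 (A weak hint).** *With probability at least $1-\eta/(2n)$, Step 2 produces a hint with $|\langle\hat s,\bar x^i\rangle|\ge2c_1$ for some $i\in U$.*

The remaining steps rest on the following consequence of (G2).

**Lemma 2.8 (One heavy direction).** *$\Pi_{\bar x^i}\preceq T_{1_{S_i}}\preceq\Pi_{\bar x^i}+2\beta I$.*

In particular, every true row is an approximate eigenvector of every $T_z$. The trace constraint in (2.2) then confines the row to a subspace of bounded dimension.

**Proposition 2.9 (Amplification).** *If $|\langle\hat s,\bar x^i\rangle|\ge2c_1$, then the net in Step 3 contains a point within $1/10$ of $\bar x^i$.*

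**Proposition 2.10 (Exactness).** *If $\|s^{(0)}-\bar x^i\|\le1/10$, then Step 4 records $\pm\bar x^i$.*

**Proposition 2.11 (Verification).** *A unit vector $s\in\mathcal R$ satisfies (2.3) if and only if $s=\pm\bar x^i$ for some $i$.*

### C. Extending to Arbitrary Values

Let $y=A_0x$ with $x=\omega\odot v$, where $v$ is independent of $\omega$ and $\theta\le\theta_\star$. Assume that the singular values of $A_0$ and the nonzero $|v_i|$ lie in $[2^{-b},2^b]$. Assume also that $\mathbb P[x_i\ne0]\ge\gamma$ for all $i$.

The kurtosis of $x$ may be exponential in $b$. We reduce it by rejecting large samples. The norm used for this must be chosen with care, since an arbitrary norm could favor samples in which several atoms cancel.

**Lemma 2.12 (Preconditioning).** *Using $\mathrm{poly}(n,b,1/\gamma,1/\eta)$ samples and time, one can compute an invertible matrix $B$ and an integer $J\le Cn(b+\log n)/\gamma$ such that the following holds with probability at least $1-\eta$. Let $D=BA_0$, with columns $d_i$. Then $\|Dx\|\le2^J$ almost surely, and for every $i$,*

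$$
|w_i|\,\|d_i\|\le3\|Dw\|\quad\text{for all }w\in\mathbb R^n,\tag{2.4}
$$

$$
\mathbb E\,\frac{x_i^2\|d_i\|^2}{1+\|Dx\|^2}\ge\frac{0.6\,\gamma}{n}.\tag{2.5}
$$

For each fresh sample $y$, draw $r$ uniformly from $\{1,2,4,\dots,2^J\}$. Let $f(\zeta)=(1+\zeta^2)^{-2}$. Output $y'=y/r$ with probability $f(\|By\|/r)$, and output $y'=0$ otherwise. Then $y'=A_0x'$, where $x'$ is $x/r$ or $0$.

**Lemma 2.13 (Regularity).** *After each coordinate is normalized to have second moment one, the following hold.*

*(a) The vector $x'$ is $(K,1/(2n))$-regular with $K=C(J+1)^2n^2/\gamma^2$. Its nonzero entries have magnitude at least $2^{-2b-J}$.*

*(b) The vector $x$ of Theorem 1.2 is $(K,1/2)$-regular, without any preprocessing.*

## III. Discussion

For complete dictionaries, a random mask of constant density makes recovery tractable, whatever the values are. This answers the question of sparsity versus independence raised in [1], as far as the values are concerned.

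Several problems remain open.

- We do not reach the range $\theta<1/3$ that [1], [2] obtain for Gaussian values.
- Our algorithm is not practical. Section I-B shows that a global landscape analysis in this model would need a different objective.
- Theorem 2.1 tolerates any perturbation of small constant relative energy, through (P1). The later steps use exact zeros, and we prove no recovery guarantee under noise.
- The overcomplete case needs new ideas, because the rows of $X_0$ then no longer lie in $\mathrm{row}(Y)$.

## IV. Proofs of Technical Results

We will often use the following consequence of (R1) and Cauchy–Schwarz. If $\phi(0)=0$ and $\mathcal G\subseteq\sigma(x_{-i})$, then

$$
\mathbb E[\phi(x_i)\mid\mathcal G]^2\le\theta_0\,\mathbb E[\phi(x_i)^2\mid\mathcal G].\tag{4.1}
$$

### A. Proof of Theorem 2.1

Put $m=\langle M,M'\rangle+\theta_0d$. Since $\|Z\|^2=d$, constraint (P1) for both solutions gives

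$$
\sum_{\ell,\ell'}\langle\Xi^\ell,\Xi'^{\ell'}\rangle\ge d-\frac d2-\frac d{16}=\frac{7d}{16}.\tag{4.2}
$$

Fix $k\ge0$ and $\lambda_k>0$. Let $W^\ell=\lambda_k\Xi'^{\ell-k}$ for $\ell\ge k$, and let $W^\ell=0$ otherwise. Constraint (P3) for $(M',\Xi')$, tested against $M$, gives

$$
N_M(W)\le\lambda_k^4\,4^{-k}N_M(\Xi')\le1200\,\lambda_k^4\,4^{-k}m .
$$

Insert $W$ into (P2) for $(M,\Xi)$, divide by $\lambda_k$, and choose $\lambda_k=320\cdot2^{k/2}$. This gives

$$
\sum_{\ell\ge k}\langle\Xi^\ell,\Xi'^{\ell-k}\rangle\le2^{-k/2}\Big(1200\cdot320^3\,m+\frac d{32}\Big).
$$

Exchanging the two solutions gives the same bound for the terms with $\ell'-\ell=k\ge1$. Since $\sum_{k\ge0}2^{-k/2}<7/2$, comparison with (4.2) yields

$$
\frac{7d}{16}\le7\Big(1200\cdot320^3\,m+\frac d{32}\Big).
$$

Thus $m\ge d/(32\cdot1200\cdot320^3)>7\cdot10^{-13}d$. The claim follows when $\theta_0\le c_0$. ∎

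### B. Proofs for Section II-B

**Proof of Lemma 2.3.** (a) By symmetry, $M(u,u,h,h)=\langle uh^*,M\cdot uh^*\rangle$ and $M(u,h,h,h)=\langle uh^*,M\cdot hh^*\rangle$. The two inequalities follow from positive semidefiniteness and Cauchy–Schwarz. The Hessian of $M(u)$ is $12M(u,u,\cdot,\cdot)\succeq0$. Since $M\cdot I=I$, we also have

$$
\|u\|^4=\langle uu^*,M\cdot I\rangle^2\le M(u)\,d .
$$

(b) The trace is $\sum_{ij}M_{ijij}=d$. Factor $M_{ijkl}=\sum_a(H_a)_{ij}(H_a)_{kl}$ with symmetric matrices $H_a$. The identity $\sum_kM_{ikkj}=\delta_{ij}$ says that $\sum_aH_a^2=I$. Using $M_{ijkl}=M_{ikjl}$, we obtain

$$
\langle S,M\cdot S\rangle=\sum_a\langle H_aS,SH_a\rangle\le\frac12\sum_a\big(\|H_aS\|_F^2+\|SH_a\|_F^2\big)=\|S\|_F^2 .
$$

(c) By (b), $M^2\preceq M$. Hence for every $u$,

$$
\sum_{k,l}\|(M\cdot e_ke_l^*)u\|^2=\sum_j\|M\cdot ue_j^*\|_F^2\le\sum_jM(u,e_j,u,e_j)=\|u\|^2.\qquad∎
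$$

**Proof of Proposition 2.4.** Let $\mathcal F_k=\sigma(x_1,\dots,x_k)$. The vectors $s_k=\sum_{i\in U,\,i\le k}\xi_ie_i$ form a martingale with $s_n=\xi_U$.

Fix $k\in U$ and expand $M(s_{k-1}+\xi_ke_k)$. The term linear in $\xi_k$ has mean zero. By Lemma 2.3(a), the cubic term satisfies

$$
4|\xi_k^3M(s_{k-1},e_k,e_k,e_k)|\le2\xi_k^2M(s_{k-1},s_{k-1},e_k,e_k)+2\xi_k^4M(e_k).
$$

Write $\Lambda=\mathbb EM(\xi_U)$ and $\nu_k=\mathbb E[\xi_k^2\mid\mathcal F_{k-1}]$. Summing over $k$ gives

$$
\Lambda\le8\sum_{k\in U}\mathbb E\big[\nu_kM(s_{k-1},s_{k-1},e_k,e_k)\big]+3\sum_{k\in U}\mathbb E[\xi_k^4]M(e_k).
$$

The quadratic form $M(\cdot,\cdot,e_k,e_k)$ is convex, and $\nu_k\ge0$ is $\mathcal F_{k-1}$-measurable. By Jensen's inequality, replacing $s_{k-1}$ by $s_n$ can only increase the first sum. Cauchy–Schwarz and Lemma 2.3(b) then bound that sum by

$$
\mathbb E\big\langle s_ns_n^*,M\cdot\operatorname{diag}(\nu_k)\big\rangle\le\Lambda^{1/2}\Big(\sum_{k\in U}\mathbb E\nu_k^2\Big)^{1/2}.
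$$

Since $\nu_k\le\mathbb E[u_k^2\mid\mathcal F_{k-1}]$, inequality (4.1) gives $\mathbb E\nu_k^2\le\theta_0\mathbb Eu_k^4$. Also $\mathbb E\xi_k^4\le16\,\mathbb Eu_k^4$. Finally apply $8\sqrt{\Lambda a}\le\Lambda/2+32a$ and rearrange. ∎

**Proof of Proposition 2.5.** Each failure probability below, including the indicated unions, is at most $\eta/20$ when the constant in (2.1) is large enough.

*(G1).* Since $\mathbb E\|x\|^4\le Kn^2$, we have $\mathbb E\|XX^*/p-\mathbb Exx^*\|_F^2\le Kn^2/p$. Two applications of Markov's inequality give

$$
\|XX^*/p-\mathbb Exx^*\|_F\le\min\{\theta_0,\sigma/2\},\qquad \max_t\|x_t\|^4\le20Kn^2p/\eta.\tag{4.3}
$$

The first bound implies (G1) and $XX^*\succeq(\sigma p/2)I$.

*(G2).* Let $X_{-i}$ be $X$ without row $i$. Let $g_t$ be the columns of $(X_{-i}X_{-i}^*)^{-1/2}X_{-i}$, so that $\sum_tg_tg_t^*=I$. Under (4.3),

$$
\max_t\|g_t\|^2\le R:=\frac{2n}{\sigma}\sqrt{\frac{20K}{\eta p}} .
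$$

Condition on any $X_{-i}$ of full row rank that satisfies this last bound. The indicators $\mathbb 1_{t\in S_i}$ are then independent, with means at most $\theta_0$. By Lemma A.1,

$$
\mathbb P\Big[\Big\|\sum_{t\in S_i}g_tg_t^*\Big\|\ge\beta\ \Big|\ X_{-i}\Big]\le n\,2^{-\beta/R}.
$$

A union bound over $i$ proves (G2).

*(G3).* Discarding the values $x_i^2>4^L$ lowers the expectation in (R2) by at most $K4^{-L}\le\theta_0$. The truncated integrand is

$$
\int_0^{4^L}\mathbb 1\{a<x_i^2\le4^L,\ w^*x\ne0\}\,da .
$$

For fixed $i$, these sets form a class of VC dimension $O(n)$. By Lemma A.3 and a union bound over $i$, the empirical means are uniformly within $C4^L\sqrt{(n+\log(n/\eta))/p}$ of their expectations. This is at most $\theta_0$, because $4^L\le4K/\theta_0$. Finally, $1/257-2\theta_0\ge1/300$.

*(G4).* Define

$$
u_i^\ell=x_i\mathbb 1_{2^{\ell-1}<|x_i|\le2^\ell},\qquad \xi_i^\ell=u_i^\ell-\mathbb E[u_i^\ell\mid x_1,\dots,x_{i-1}].
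$$

Applying this construction to each column of $X$ defines $\Xi^\ell$. Note that $|\xi_i^\ell|\le2^{\ell+1}$ and $\sum_\ell\mathbb E(u_i^\ell)^2\le1$.

Put $\tilde x_i=\sum_\ell u_i^\ell$. Then

$$
x_i-\sum_\ell\xi_i^\ell=(x_i-\tilde x_i)+\mathbb E[\tilde x_i\mid x_1,\dots,x_{i-1}].
$$

The first term has second moment at most $\theta_0/4+K4^{-L}\le5\theta_0/4$. The second has second moment at most $\theta_0$, by (4.1). So their sum has second moment at most $5\theta_0$, and its fourth moment is at most $16K$. Chebyshev's inequality and a union bound over $i$ give the first assertion.

Next,

$$
2^{2\ell/3}\,\mathbb E|\xi_i^\ell|^{4/3}\le2^{2\ell/3}\,2^{4/3}\,\mathbb E|u_i^\ell|^{4/3}\le4\,\mathbb E(u_i^\ell)^2 .
$$

Thus $\sum_\ell2^{2\ell/3}|\xi_i^\ell|^{4/3}$ has mean at most $4$. It is also bounded by $4^{L+1}$. Chebyshev's inequality and a union bound give the second assertion.

For the last assertion, let $\zeta^\ell=\xi^\ell\otimes\xi^\ell$ and $\Gamma_\ell=\mathbb E[\zeta^\ell\zeta^{\ell*}]$. We have $\|\zeta^\ell\|^2\le256K^2n^2/\theta_0^2$. Apply Lemma A.1 after conjugating by $(\Gamma_\ell+\theta_0I)^{-1/2}$, and take a union bound over $\ell$. This gives

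$$
\frac1p\sum_t\zeta_t^\ell\zeta_t^{\ell*}\preceq6(\Gamma_\ell+\theta_0I)\quad\text{for all }\ell .
$$

On this event, take any $U$ and any $M\in\mathcal M_{|U|}$, extended by zero. Pair both sides with $M$, which is positive semidefinite with trace $|U|$. Proposition 2.4 and $\mathbb E(u_i^\ell)^4\le4^\ell\,\mathbb E(u_i^\ell)^2$ give

$$
N_M(\Xi_U)\le6\sum_{i\in U}\big(96M(e_i)+64\theta_0\big)+8\theta_0|U|\le600\sum_{i\in U}\big(M(e_i)+\theta_0\big).\qquad∎
$$

**Proof of Proposition 2.6.** For $h$ in the span of the rows other than $x^i$, (G2) gives

$$
|\langle\bar x^i,h\rangle|=|\langle\bar x^i,h1_{S_i}\rangle|\le\sqrt\beta\,\|h\|.\tag{4.4}
$$

Obtain $\widetilde X$ by projecting each row of $X_U$ onto the orthogonal complement of $F$. By (4.4) and (G1), $\|X_U-\widetilde X\|^2\le2\beta d$.

Let $\Gamma=\widetilde X\widetilde X^*/p$, with eigenvalues $\lambda_k^2$, where $\lambda_k>0$. The diagonal entries of $\Gamma$ are at most $1+\theta_0$. The number $1/(\Gamma^{-1})_{ii}$ is the squared distance from $x^i$ to the span of all the other rows of $X$. By (4.4), it is at least $(1-\beta)(1-\theta_0)$. Hence

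$$
\|\widetilde X-\Gamma^{-1/2}\widetilde X\|^2=\sum_k(\lambda_k-1)^2\le\sum_k(\lambda_k-\lambda_k^{-1})^2=\operatorname{tr}\Gamma+\operatorname{tr}\Gamma^{-1}-2d\le2\beta d .
$$

The rows of $Z$ and of $\Gamma^{-1/2}\widetilde X$ are orthobases of the same space. So $Z=O\Gamma^{-1/2}\widetilde X$ for an orthogonal $O$, and $\|Z-OX_U\|^2\le9\beta d$.

We now check the three constraints.

- By (G4), the left side of (P1) is at most $3\sqrt{\beta d}+3\sqrt{\theta_0d}\le\sqrt d/8$.
- Young's inequality gives $|\xi w|\le4^{-\ell}w^4+2^{2\ell/3}|\xi|^{4/3}$. Applying it entrywise in the basis $(a_i)$ yields $\langle\Xi_\star,W\rangle\le N_{M_\star}(W)+5d$.
- The set $\mathcal M_d$ is rotation invariant, and $\sum_iM'(a_i)=\langle M_\star,M'\rangle$. So (G4) gives (P3) with constant $600$. ∎

**Proof of Proposition 2.7.** Theorem 2.1 and Proposition 2.6 give $\sum_iM(a_i)\ge c_0d$. Each term is at most $1$. So at least $c_0d/2$ indices satisfy $M(a_i)\ge c:=c_0/2$. At most $c_0d/4$ indices satisfy $\|a_i^*Z-x^i\|^2>36\beta/c_0$. We can therefore fix $i\in U$ such that $a=a_i$ satisfies

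$$
M(a)\ge c,\qquad \|a^*Z-x^i\|\le6\sqrt{\beta/c_0}.
$$

Write $G=g\,aa^*+G'$, where $g=a^*Ga$ is standard Gaussian and independent of $G'$. The matrix $H=M\cdot aa^*$ is positive semidefinite, has trace one, and satisfies $a^*Ha\ge c$.

By Lemma 2.3(c), $\mathbb E(M\cdot G')^2\preceq\mathbb E(M\cdot G)^2\preceq I$. By Lemma A.2, $\|M\cdot G'\|\le\tau:=\sqrt{2\log(4d)}$ with probability at least $1/2$. Independently, $g\ge8\tau/c$ with probability at least $(4d)^{-128/c^2}$. So, with probability at least $1-\eta/(2n)$, both events occur in some trial.

In that trial, $\|g^{-1}M\cdot G-H\|\le c/8$. Let $P$ project onto the eigenvectors of $g^{-1}M\cdot G$ with eigenvalue at least $c/4$. By Weyl's inequality, $\operatorname{rank}P\le8/c$. Moreover,

$$
\frac{7c}8\le a^*(g^{-1}M\cdot G)a\le\frac c4+\frac98\|Pa\|^2,
$$

so $\|Pa\|^2\ge c/2$. Some eigenvector $u$ therefore satisfies $|u^*a|\ge c/4=c_0/8$.

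The hint $\hat s=u^*Z$ is a unit vector, and $\langle\hat s,a^*Z\rangle=u^*a$. For small $\theta_0$, it follows that

$$
|\langle\hat s,\bar x^i\rangle|\ge\frac{c_0/8-6\sqrt{\beta/c_0}}{\sqrt{1+\theta_0}}\ge\frac{c_0}{10}=2c_1.\qquad∎
$$

**Proof of Lemma 2.8.** Write $h=\lambda\bar x^i+h'$, with $h'$ in the span of the other rows. The vectors $h$ and $h'$ agree outside $S_i$. So (G2) gives

$$
\|h'1_{S_i}\|^2\le\frac\beta{1-\beta}\|h'1_{S_i^c}\|^2\le2\beta\|h\|^2 .
$$

The coefficient of $h1_{S_i}$ along $\bar x^i$ is $\langle h,\bar x^i\rangle$. Its component orthogonal to $\bar x^i$ equals that of $h'1_{S_i}$. Hence

$$
\langle h,\bar x^i\rangle^2\le\|h1_{S_i}\|^2\le\langle h,\bar x^i\rangle^2+2\beta\|h\|^2.\qquad∎
$$

**Proof of Proposition 2.9.** Write $\bar x=\bar x^i$. By Lemma 2.8, the pair $(1_{S_i},\Pi_{\bar x})$ satisfies (2.2). Let $(z,Q)$ be optimal. The feasible operators form a convex set, and $Q$ is its point of minimum norm. Therefore

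$$
\lambda:=\langle\bar x,Q\bar x\rangle=\operatorname{tr}(Q\Pi_{\bar x})\ge\|Q\|_F^2\ge c_1^4 .
$$

For $h\in\mathcal R$ orthogonal to $\bar x$, Lemma 2.8 gives

$$
|\langle h,T_z\bar x\rangle|\le\|h1_{S_i}\|\le\sqrt{2\beta}\,\|h\|.
$$

Thus $\|Q\bar x-\lambda\bar x\|\le\sqrt{2\beta}+3\beta\le2\sqrt\beta$. On $E^\perp$, all eigenvalues of $Q$ are below $c_1^4/2$. It follows that

$$
\operatorname{dist}(\bar x,E)\le4\sqrt\beta/c_1^4\le1/50
$$

for small $\theta_0$. The normalized projection of $\bar x$ onto $E$ is within $1/25$ of $\bar x$, and within $1/20$ of a net point. ∎

**Proof of Proposition 2.10.** Every $h\in\mathcal H$ satisfies $|\langle h,\bar x^i\rangle|\le\|h\|/10$. By Lemma 2.8,

$$
\|h1_{S_i}\|^2\le(1/100+2\beta)\|h\|^2\le\|h\|^2/64.\tag{4.5}
$$

In particular, $1_{S_i}\in\mathcal Z$.

Let $s_\star=\bar x^i/\langle\bar x^i,s^{(0)}\rangle$, which lies in $s^{(0)}+\mathcal H$. Put $\delta_k=s^{(k)}-s_\star\in\mathcal H$, and note that $\|\delta_0\|\le1$. For the weights $z$ chosen at iteration $k$, let $\langle\cdot,\cdot\rangle_z$ and $\|\cdot\|_z$ carry the weights $1-z_t$.

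Comparing $z$ with $1_{S_i}$ gives

$$
\|s^{(k)}\|_z\le\|s^{(k)}1_{S_i^c}\|\le\|\delta_k\|.
$$

Hence $\|s_\star\|_z\le2\|\delta_k\|$. The normal equations give $\langle s^{(k+1)},\delta_{k+1}\rangle_z=0$. Since $s_\star$ is supported on $S_i$, (4.5) yields

$$
\tfrac{15}{16}\|\delta_{k+1}\|^2\le\|\delta_{k+1}\|_z^2=-\langle s_\star,\delta_{k+1}1_{S_i}\rangle_z\le2\|\delta_k\|\cdot\tfrac18\|\delta_{k+1}\| .
$$

So $\|\delta_{k+1}\|\le\frac4{15}\|\delta_k\|$.

After the last iteration, every entry of the error has magnitude at most $\sqrt p\,\|\delta_k\|\le2^{-b-3}$. The nonzero entries of $s_\star$ have magnitude at least $2^{-b-1}$. Therefore $\hat S=S_i$. By Lemma 2.8, the only vectors of $\mathcal R$ supported in $S_i$ are the multiples of $\bar x^i$. ∎

**Proof of Proposition 2.11.** True rows pass the test, by Lemma 2.8.

Conversely, suppose that $s=w^*X$ passes and that $w$ has at least two nonzero entries. Let $S=\operatorname{supp}s$, and choose $i$ with $w_i\ne0$. By (G1), (G3) and (2.3),

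$$
\langle s,\bar x^i\rangle^2\ge\|\bar x^i1_S\|^2-2\beta\ge1/301-2\beta .
$$

Let $h$ be the unit vector in the direction of $s-w_ix^i\neq0$. It lies in the span of the other rows and is supported in $S\cup S_i$. By (2.3) and (G2),

$$
1\le\|h1_S\|^2+\|h1_{S_i}\|^2\le\langle h,s\rangle^2+3\beta .
$$

Together with (4.4), this gives $|\langle s,\bar x^i\rangle|\le\sqrt\beta+\sqrt{3\beta}$. For small $\theta_0$, the two bounds on $\langle s,\bar x^i\rangle$ contradict each other. ∎

### C. Proof of Theorem 2.2

*Correctness.* Condition on (G1)–(G4). By Proposition 2.11, the list $F$ only ever contains true rows. The conditions (G1)–(G4) cover all subsets $U$ at once. So Propositions 2.6, 2.7, 2.9 and 2.10 apply in every round, whichever rows were found earlier. Each round adds a new row with probability at least $1-\eta/(2n)$. The total failure probability is at most $\eta$.

*Running time.* There are polynomially many hints, and each net has size bounded by an absolute constant. It remains to solve the convex programs, which we do by the ellipsoid method [26].

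For $\mathsf P(Z)$, a violated constraint can be found in polynomial time, up to any prescribed accuracy.

- For (P2), maximize $\langle\Xi,W\rangle-N_M(W)$ over $W$. By Lemma 2.3(a), this function is concave and its maximizers lie in an explicit ball.
- For (P3), maximize the linear function $N_{M'}(\Xi)-1200\langle M,M'\rangle$ over $\mathcal M_d$. This is a semidefinite program.

Taking $M'=M$ in (P3) and using Lemma 2.3 bounds the feasible set. For an inner ball, mix $M_\star$ with a small multiple of the tensor

$$
(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/(d+2),
$$

which belongs to $\mathcal M_d$ and is positive definite on symmetric matrices. Because Proposition 2.6 leaves a factor of two in each constant, a ball of inverse-polynomial radius around the resulting point is feasible with slack. The ball is taken within the affine constraints defining $\mathcal M_d$. Approximate separation therefore finds a feasible point.

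The programs in Steps 3 and 4 are bounded semidefinite programs. They are strictly feasible for the hints used in Propositions 2.9 and 2.10, so they can be solved to accuracy $\varepsilon$ in time polynomial in $p$ and $\log(1/\varepsilon)$. We impose the same time limit for all other hints.

In Step 3, strong convexity of $\|Q\|_F^2$ shows that a small constant $\varepsilon$ gives $\lambda\ge0.9c_1^4$. This suffices for small $\theta_0$. In Step 4, an additive error $\varepsilon$ in $\|s^{(k)}\|_z$ adds at most $\varepsilon$ to $\|\delta_{k+1}\|$. So $\varepsilon=2^{-b-5}/\sqrt p$ suffices. ∎

### D. Proofs for Section II-C and Theorems 1.1 and 1.2

**Proof of Lemma 2.12.** Let $\varepsilon=\gamma/n$. For invertible $B$ and $D=BA_0$, define

$$
\Sigma(B)=\mathbb E\,\frac{Dx(Dx)^*}{1+\|Dx\|^2},\qquad \Phi(B)=\mathbb E\log(1+\|Dx\|^2)-2\varepsilon\log|\det D| .
$$

*The potential is bounded.* Let $d_j$ be the longest column of $D$. Condition on $v$, with $v_j\ne0$, and on all mask entries except $\omega_j$. The two possible values of $Dx$ differ by $v_jd_j$, and each has probability at least $\theta$. Hence

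$$
\mathbb P\big[\|Dx\|\ge2^{-b-1}\|d_j\|\big]\ge\theta\,\mathbb P[v_j\ne0]\ge\gamma .
$$

Since $|\det D|\le\|d_j\|^n$, we obtain $\Phi(B)\ge-2(b+1)$. Also $\Phi(I)\le\log(1+16^bn)+2b$.

*Descent.* Start from $B=I$. At each step, use fresh samples to compute $\hat\Sigma$ with $\|\hat\Sigma-\Sigma(B)\|\le\varepsilon/10$. This is possible because $Dx=By$ is observed. The summands have Frobenius norm at most one, so Chebyshev's inequality gives a polynomial sample size.

Stop if all eigenvalues of $\hat\Sigma$ lie in $[0.7\varepsilon,1.3\varepsilon]$. Otherwise, take a unit eigenvector $u$ whose eigenvalue lies outside this interval. Replace $B$ by $(I+a\,uu^*)^{1/2}B$, where $a=1/10$ if the eigenvalue is too small and $a=-1/10$ if it is too large.

By $\log(1+t)\le t$, the potential changes by at most

$$
a\,u^*\Sigma(B)u-\varepsilon\log(1+a).
$$

In the two cases we have $u^*\Sigma(B)u\le0.8\varepsilon$ and $u^*\Sigma(B)u\ge1.2\varepsilon$, respectively. In both, the change is at most $-\varepsilon/100$. So the process stops after $k\le C(b+\log n)/\varepsilon$ steps, and then

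$$
0.6\,\varepsilon I\preceq\Sigma:=\Sigma(B)\preceq1.4\,\varepsilon I .
$$

Since $\|B\|\le2^k$, we may take $J=k+2b+\lceil\log_2n\rceil$.

*Proof of (2.4).* Fix $i$. Let $\hat d=d_i/\|d_i\|$, and let $x^0$ be $x$ with coordinate $i$ set to zero. Put

$$
\varphi_g(x)=\frac{(g^*Dx)^2}{1+\|Dx\|^2}.
$$

Let $g$ be a unit vector orthogonal to $\hat d$, so that $g^*Dx=g^*Dx^0$. There are two cases.

- If $\|Dx\|\ge\|Dx^0\|/2$, then $\varphi_g(x)\le4\varphi_g(x^0)$.
- Otherwise, $Dx^0$ is within $\|Dx^0\|/2$ of the line spanned by $\hat d$. Then $(\hat d^*Dx^0)^2\ge\frac34\|Dx^0\|^2$, and so
$$
\varphi_g(x)\le\frac{\|Dx^0\|^2}{1+\|Dx^0\|^2}\le\tfrac43\varphi_{\hat d}(x^0).
$$

The vector $x^0$ is independent of $\omega_i$ and equals $x$ when $\omega_i=0$. Hence

$$
\mathbb E[\omega_i\varphi_g(x)]\le\frac\theta{1-\theta}\cdot\frac{16}3\cdot1.4\,\varepsilon\le9\theta\varepsilon .
$$

Let $q^*$ be row $i$ of $D^{-1}$, and let $\hat q=q/\|q\|$. Since $q^*Dx=x_i$ vanishes when $\omega_i=0$, Cauchy–Schwarz gives

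$$
|g^*\Sigma\hat q|\le\sqrt{9\theta\varepsilon\cdot1.4\varepsilon}\le3.6\sqrt\theta\,\varepsilon .
$$

Decompose $\hat q$ into its components along $\hat d$ and orthogonal to $\hat d$. This gives

$$
0.6\,\varepsilon\le\hat q^*\Sigma\hat q\le1.4\,\varepsilon\,|\hat q^*\hat d|+3.6\sqrt\theta\,\varepsilon .
$$

Thus $|\hat q^*\hat d|\ge1/3$. Since $q^*d_i=1$, this means $\|q\|\|d_i\|\le3$. Now (2.4) follows from $w_i=q^*Dw$.

*Proof of (2.5).* The left side equals $\|d_i\|^2q^*\Sigma q$. This is at least $0.6\,\varepsilon$, because $\|q\|\|d_i\|\ge1$. ∎

**Proof of Lemma 2.13.** (a) Properties (R1) and (R2) do not depend on the scaling of the coordinates. Write $f_r(x)=f(\|Dx\|/r)$. We use the implication

$$
\|D\tilde x\|\le4\|Dx\|\quad\Longrightarrow\quad f_r(x)\le256\,f_r(\tilde x).\tag{4.6}
$$

*(R1).* By (2.4), $\|Dx^0\|\le4\|Dx\|$. For any measurable set $\mathcal E$,

$$
\begin{aligned}
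\mathbb P[x'_i\ne0,\ x'_{-i}\in\mathcal E]
&\le256\,\theta\,\mathbb E\big[f_r(x^0)\mathbb 1_{\mathcal E}(x_{-i}/r)\big]\\
&=\frac{256\,\theta}{1-\theta}\,\mathbb E\big[(1-\omega_i)f_r(x)\mathbb 1_{\mathcal E}(x_{-i}/r)\big]\\
&\le\theta_0\,\mathbb P[x'_{-i}\in\mathcal E].
\end{aligned}
$$

*(R2).* Fix $w$ with $w_i\ne0$. For $j\ne i$, write $\omega_j=\omega'_j\epsilon_j$, where $\omega_j'\sim\mathrm{Ber}(2\theta)$ and $\epsilon_j\sim\mathrm{Ber}(1/2)$ are all independent. Condition on $v$, $\omega'$, $r$ and the event $x_i\ne0$. Let

$$
\mathcal J=\{j\ne i:\ \omega'_jw_jv_j\ne0\}.
$$

If $\mathcal J$ is empty, then $w^*x\ne0$. Otherwise choose $j\in\mathcal J$ minimizing $|v_j|\|d_j\|$. Flipping $\epsilon_j$ is a measure-preserving involution $x\mapsto\tilde x$ that fixes $x_i$.

Suppose $w^*x=0$. Then $w^*\tilde x\ne0$. Also $x_k\ne0$ for some $k\in\mathcal J$, because the term $w_ix_i$ must be cancelled. By the choice of $j$ and (2.4),

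$$
\|D\tilde x\|\le\|Dx\|+|v_j|\|d_j\|\le\|Dx\|+|x_k|\|d_k\|\le4\|Dx\| .
$$

Now (4.6) gives

$$
\mathbb E[x_i'^2\mathbb 1_{w^*x'=0}]\le256\,\mathbb E[x_i'^2\mathbb 1_{w^*x'\ne0}],
$$

which is (R2).

*(R3).* By (2.4) and $\zeta^4f(\zeta)\le1$, we have $\|d_i\|^4\,\mathbb Ex_i'^4\le81$.

For the second moment, keep only the smallest allowed $r$ with $r\ge\|Dx\|$. For that $r$, we have $f_r(x)\ge1/4$ and $r^2\le4(1+\|Dx\|^2)$. By (2.5),

$$
\|d_i\|^2\,\mathbb Ex_i'^2\ge\frac{0.6\,\gamma}{16(J+1)n}.
$$

This gives the stated $K$. After normalization, (4.1) implies

$$
\mathbb E(w^*x')^2\ge\max_i\,w_i^2\,\mathbb E\operatorname{Var}(x_i'\mid x'_{-i})\ge(1-\theta_0)\|w\|^2/n .
$$

Before normalization, the nonzero entries of $x'$ have magnitude between $2^{-b-J}$ and $2^b$. This gives the last claim of (a).

(b) Property (R1) is immediate. The involution above, with $f\equiv1$ and $r=1$, proves (R2) with $1/2$ in place of $1/257$. After normalization,

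$$
\mathbb E(w^*x)^2\ge\mathbb E\operatorname{Var}(w^*x\mid v)=(1-\theta)\|w\|^2.\qquad∎
$$

**Proof of Theorem 1.2.** Absorb the normalization into $A_0$, and apply Lemma 2.13(b) and Theorem 2.2. Once $X_0$ is known, $A_0=YX_0^*(X_0X_0^*)^{-1}$. ∎

**Proof of Theorem 1.1.** Let $v$ be a uniformly random column of $V$. Then $\mathbb P[x_i\ne0]\ge\gamma:=\alpha\theta$ for all $i$.

Suppose first that we have i.i.d. samples of $y=A_0(\omega\odot v)$. Apply Lemma 2.12, resample as in Section II-C, and apply Theorem 2.2 through Lemma 2.13(a). Allow failure probability $\eta/3$ in Lemma 2.12 and in Theorem 2.2. This uses $p'=\mathrm{poly}(n,b,1/\gamma,1/\eta)$ samples.

The resampled matrix $Y'$ has rank $n$. So each recovered row equals $q^*Y'$ for a unique $q$, and these vectors $q^*$ are the rows of $A_0^{-1}$ up to scale and order. They determine $A_0$, and applying them to $Y$ gives $X_0$.

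To simulate the i.i.d. samples, draw $p'$ column indices of $Y$ uniformly with replacement. Distinct columns have independent masks. So the drawn columns can be coupled to agree with i.i.d. samples unless an index repeats. A repetition has probability at most $p'^2/p$. Taking $p_\star\ge3p'^2/\eta$ completes the proof. ∎

## Appendix: Technical Tools and Basic Facts Used in Proofs

**Lemma A.1 (Matrix Chernoff bound [24]).** *Let $H_t$ be independent positive semidefinite $m\times m$ matrices with $\|H_t\|\le R$ and $\|\sum_t\mathbb EH_t\|\le\mu$. For $s\ge6\mu$,*

$$
\mathbb P\Big[\Big\|\sum_tH_t\Big\|\ge s\Big]\le m\,2^{-s/R}.
$$

**Lemma A.2 (Matrix Gaussian series [24]).** *Let $H_k$ be fixed symmetric $m\times m$ matrices with $\sum_kH_k^2\preceq I$, and let $g_k$ be i.i.d. standard Gaussian. For $s\ge0$,*

$$
\mathbb P\Big[\Big\|\sum_kg_kH_k\Big\|\ge s\Big]\le2m\,e^{-s^2/2}.
$$

**Lemma A.3 (VC inequality; see [25, Ch. 8], combined with the bounded differences inequality).** *Consider a class of sets of VC dimension $m\ge1$, and $p$ i.i.d. samples. With probability at least $1-\delta$, every set in the class has empirical frequency within $C\sqrt{(m+\log(1/\delta))/p}$ of its probability.*
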